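\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand\Erw{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\Po{\mathrm{Po}}
\newcommand\eul{\mathrm e}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf 1}
\newcommand\cB{\mathcal B}
\newcommand\vs{\mathbf s}
\newcommand\whp{w.h.p.}
\newcommand\scal[2]{\langle #1,#2\rangle}

\begin{document}

\title{Core forging and the connectivity threshold of random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Join two satisfying assignments of a random $k$-CNF if they differ in one variable. We prove that the resulting graph ceases to be connected at clause density $(1+o_k(1))2^k\ln2/k$, a factor of order $\ln k$ before the solution space shatters. This is also the density at which the first solutions with a non-empty Warning Propagation core appear. We find these solutions by means of a generative model in which the core is laid down before the clauses, combined with a second moment argument with signed weights.
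\end{abstract}

\maketitle

\section{Introduction}

\subsection{The connectivity problem}
The \emph{solution graph} of a Boolean formula has the satisfying assignments as its vertices, two of them being adjacent if they differ in exactly one variable. Its components are the \emph{clusters}. A variable is \emph{frozen} in a cluster if it takes only one value there. Connectivity of the solution graph is the condition for single-site Glauber dynamics to be irreducible, and its worst-case complexity was investigated in~\cite{GKMP}. We ask at which clause density $r$ the solution graph of a random $k$-CNF falls apart.

Solutions exist up to density $(1+o_k(1))2^k\ln 2$ \cite{AP,DSS}. The cavity method predicts that nearly all of them form a single cluster until $r\sim2^k\ln k/k$ \cite{KMRSZ}. The first proofs of clustering, by M\'ezard, Mora and Zecchina~\cite{MMZ} and by Achlioptas and Ricci-Tersenghi~\cite{ART}, concern densities of order $2^k$. Achlioptas and Coja-Oghlan~\cite{ACO} then showed that the solution space shatters, and in particular is disconnected, from $(1+o_k(1))2^k\ln k/k$ onwards. In the other direction, for $r\le2^{ck}$ with a constant $c<1$ nearly all solutions are linked by steps of logarithmic length~\cite{Chen}. Single-variable connectivity is also the subject of a recent preprint by Wang, Yin, Yu and Zhang~\cite{WYYZ}, which discusses typical solutions and the scale $2^k\ln k/k$. We know that paper only in part and use nothing from it.

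Information on typical solutions cannot decide connectivity, because one exceptional solution suffices to destroy it. To our knowledge the threshold has not been determined before. Here we show that it is asymptotic to $2^k\ln2/k$. The starting point is the core forging method of Coja-Oghlan, Cooley, Kang and Skubch~\cite{CCKS}, who studied the $k$-core of a random graph by prescribing the outcome of Warning Propagation and generating the graph around it.

\subsection{The threshold}
Let $\Phi$ be the formula on the variable set $V=[n]$ with $m=\lceil rn\rceil$ independent clauses, each a uniformly random $k$-tuple of literals with distinct variables. The parameters $k,r$ stay fixed as $n\to\infty$.

\begin{theorem}\label{Thm_main}
For every $0<\eps<1$ there are $k_0$ and $\beta_0>0$ such that the following holds for all $k\ge k_0$.
\begin{enumerate}[(i)]
\item If $0<r\le(1-\eps)2^k\ln2/k$, then \whp\ $\Phi$ has exactly one cluster, and no variable is frozen in it.
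\item If $(1+\eps)2^k\ln2/k\le r\le(1-\eps)2^k\ln2$, then \whp\ $\Phi$ has at least $\exp(\beta_0n)$ clusters with at least $(1-k^{-2})n$ frozen variables each.
\end{enumerate}
\end{theorem}

Clusters are sometimes defined through steps of length $o(n)$. Part (i) clearly persists under that definition. The next statement shows that the order of magnitude of the threshold does too.

\begin{corollary}\label{Cor_long}
If $k\ge k_0(\eps)$ and $2.5\cdot2^k/k\le r\le(1-\eps)2^k\ln2$, then the conclusion of Theorem~\ref{Thm_main}(ii) holds even if all solutions at Hamming distance at most $5^{-k}n$ are declared adjacent.
\end{corollary}

We do not determine the best constant for long steps, and we make no attempt to keep $k_0$ small.

\subsection{Warning Propagation}
A variable \emph{supports} a clause under an assignment $\sigma$ if it provides the only true literal of that clause. Started from a solution $\sigma$, Warning Propagation takes the following form, also known as whitening or coarsening~\cite{ART,BDSZ,MMW}. All variables begin with the mark $\mu_v(0)=1$, and
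\[
\mu_{C\to v}(t+1)=\one\{v\text{ supports }C\}\prod_{u\in C\setminus v}\mu_u(t),\qquad
\mu_v(t+1)=\one\Big\{\sum_{C\ni v}\mu_{C\to v}(t+1)\ge1\Big\}.
\]
The marks decrease with $t$. The variables whose mark remains $1$ form the \emph{core} of $\sigma$. Call a set $K\subset V$ \emph{$q$-locked} under $\sigma$ if every $v\in K$ supports at least $q$ clauses whose variables all lie in $K$. The core is the largest $1$-locked set.

\begin{fact}\label{Fact_locked}
If $K$ is $1$-locked under a solution $\sigma$, then all variables of $K$ are frozen in the cluster of $\sigma$.
\end{fact}

Indeed, the first variable of $K$ to be flipped would leave a clause violated. Our main task for Theorem~\ref{Thm_main}(ii) is to produce locked sets. Put
\[
c_q=-q\ln(1-2^{-1/q}),\qquad\text{so that}\qquad c_1=\ln2,\quad c_2=2\ln(2+\sqrt2)<2.46.
\]

\begin{theorem}\label{Thm_core}
For $q\in\{1,2\}$ and $0<\eps<1$ there are $k_0$ and $\beta_0>0$ with the following property. If $k\ge k_0$ and $(1+\eps)c_q2^k/k\le r\le(1-\eps)2^k\ln2$, then \whp\ there is a set $K$ of at least $(1-k^{-2})n$ variables that is $q$-locked under at least $\exp(\beta_0n)$ solutions of $\Phi$ with distinct restrictions to $K$.
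\end{theorem}

Maneva, Mossel and Wainwright~\cite{MMW} asked whether random formulas have non-empty cores. This was answered in~\cite{ART} for $k\ge9$ and densities of order $2^k$. Theorems~\ref{Thm_main}(i) and~\ref{Thm_core} locate, for large $k$, the density at which cores first occur.

The constant has a simple explanation. Under a fixed assignment each variable supports about $\Po(kr/2^k)$ clauses, and at $r=O(2^k/k)$ being a solution costs only a factor $\exp(-O(n/k))$. We therefore expect roughly $2^n(1-\exp(-kr/2^k))^n$ locked solutions. Braunstein, Dall'Asta, Semerjian and Zdeborov\'a~\cite{BDSZ} studied locked solutions non-rigorously for $2$-colourings of regular hypergraphs. The work lies in showing that these solutions exist, and that nothing else disconnects the solution graph earlier.

\subsection{Techniques, outline and further related work}
Near the threshold a constant fraction of the variables of a locked set support just one clause. A single unsupported variable can then unravel the whole core, so an approximate construction is of no use. Moreover, variables of very low degree have to be kept out of the core. Following the idea of~\cite{CCKS}, in Section~\ref{Sec_forge} we fix the future core $K$ first and generate the formula around it from independent pieces. Unlike the model of~\cite{CCKS}, ours only sandwiches the true distribution, which is enough here.

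Section~\ref{Sec_strategy} reduces the theorems to two propositions. In Section~\ref{Sec_second} we count the assignments that lock $K$. Achlioptas and Peres~\cite{AP} made the second moment method work for $k$-SAT by weighting clauses so as to cancel the first Fourier level. We cancel four levels. Since being supported is not a condition on a single clause, we use weights of both signs, arranged in a telescoping sum.

Section~\ref{Sec_conn} proves connectivity. Its last step adapts Haxell's lexicographic alternating tree argument~\cite{Haxell}. The corresponding question for colourings of random graphs was treated by Anastos and Frieze~\cite{AF}. There, in contrast to Theorem~\ref{Thm_main}, connectivity lasts asymptotically until shattering. For the freezing of \emph{typical} solutions see~\cite{ACO,MR}.

\subsection{Notation and preliminaries}\label{Sec_prelim}
Assignments are vectors in $\{\pm1\}^V$, and $\sigma^w$ is $\sigma$ with $w$ flipped. Formulas are multisets of ordered clauses. The first literal of a clause is its \emph{head} and the others form its \emph{tail}. We write $H$ for the binary entropy in nats. The symbol $o(1)$ refers to $n\to\infty$, whereas $o_k(1)$ is bounded by a function of $k,\eps$ that tends to $0$ as $k\to\infty$. Throughout, $k$ is large in terms of $\eps$, and $n$ is large in terms of $k$.

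Let $\Phi^*$ consist of $m$ clauses made of independent uniform literals. With probability bounded away from zero no clause of $\Phi^*$ repeats a variable, and given this event $\Phi^*$ is distributed as $\Phi$. Hence what holds \whp\ for $\Phi^*$ holds \whp\ for $\Phi$. In clauses with repetitions we count literals by position.

For $U\subset V$ let $\Pi(U,y)$ consist of $\Po(y)$ clauses made of independent uniform literals over $U$. Disjoint classes of clauses occur in $\Pi(U,y)$ independently, and for any real function $f$,
\begin{equation}\label{eqPoisson}
\Erw\prod_{C\in\Pi(U,y)}(1-f(C))=\exp(-y\,\Erw f(C)),
\end{equation}
where $C$ on the right is a uniform clause. An event of probability $\exp(-\Omega(n))$ in $\Pi(V,rn)$ has probability $o(1)$ in $\Phi^*$. We often use the bound $\pr[\Po(y)\ge t]\le(\eul y/t)^t$.

The \emph{pattern} $x(C,\sigma)\in\{\pm1\}^k$ lists the truth values of the literals of $C$, with $+1$ for true. For a function $f$ on a cube let $\hat f(A)=\Erw[f(x)x_A]$, where $x_A=\prod_{i\in A}x_i$ and $x$ is uniform. Norms of such functions refer to the uniform measure. If $C$ is a uniform clause over $U$ and $\theta=|U|^{-1}\sum_{v\in U}\sigma_v\tau_v$, then
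\begin{equation}\label{eqNoise}
\Erw\big[f(x(C,\sigma))f'(x(C,\tau))\big]=\scal f{f'}_\theta:=\sum_A\hat f(A)\hat f'(A)\theta^{|A|}.
\end{equation}

\section{Forging a core}\label{Sec_forge}

\noindent\emph{In this section $q,\eps,r$ are as in Theorem~\ref{Thm_core}, and $\gamma=r/2^k$.}
\medskip

We first choose two parameters. Let $\lambda'=(1+\eps/2)c_q/q$ and fix $0<\beta<\eps/4$ such that $-q\ln(1-\eul^{-\lambda'})\le\ln2-2\beta$. If $\gamma\le\beta$, put $\lambda=\lambda'$. Otherwise define $\lambda$ by $-q\ln(1-\eul^{-\lambda})=\beta$. In both cases $\lambda$ is bounded in terms of $\eps$, and
\begin{equation}\label{eqParam}
\lambda\ge\ln2,\qquad k\gamma\ge(1+\eps/3)q\lambda,\qquad \gamma-q\ln(1-\eul^{-\lambda})\le\ln2-\beta.
\end{equation}
Set $r_1=2^k\lambda/k$. The following procedure takes a set $K\subset V$ of size $N$ and makes all its choices independently.

\medskip
\noindent{\bf Algorithm} {\tt Forge}$(K)$.
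\begin{enumerate}
\item Generate $q$ \emph{layers}. Each layer consists of
\begin{itemize}
\item a \emph{bulk}, distributed as $\Pi(K,r_1N)$, and
\item a \emph{reserve}, which contains for every literal $l$ over $K$ three clauses with head $l$ and uniformly random tails over $K$.
\end{itemize}
\item Generate a \emph{mantle}, distributed as $\Pi(V,(r+1)n)$.
\item Output the union $\hat\Phi_-$ of the layers and the union $\hat\Phi_+$ of the layers and the mantle.
\end{enumerate}
\medskip

Each layer is meant to give every variable of $K$ one supported clause. The bulk will do so nearly always, and the reserve covers the remaining cases.

\begin{proposition}\label{Prop_sandwich}
There is a coupling of $\Phi^*$, a random set $K$ and a pair $(\hat\Phi_-,\hat\Phi_+)$, which given $K$ is distributed as the output of {\tt Forge}$(K)$, such that \whp\ $|K|\ge(1-k^{-2})n$ and $\hat\Phi_-\subset\Phi^*\subset\hat\Phi_+$.
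\end{proposition}

\begin{proof}
From a sequence of independent uniform clauses cut consecutive blocks $\Pi_0,\Pi_1,\Pi_2$ of independent Poisson lengths with means $2kn$, $(r-2k-1)n$ and $2n$. Let $\Phi^*$ be the first $m$ clauses. Then \whp\ $\Pi_0\cup\Pi_1\subset\Phi^*\subset\Pi_0\cup\Pi_1\cup\Pi_2$.

Let $K$ be the largest set such that each literal over $K$ heads at least $3q$ clauses of $\Pi_0$ lying inside $K$. It is obtained from $V$ by repeatedly removing a variable that fails this condition. Suppose that $u=\lceil n/k^2\rceil$ removals occur, and let $U$ be the set of the first $u$ removed variables. Then every $v\in U$ has a literal that heads fewer than six clauses with tail outside $U$. For a fixed $U$ these events are independent, and each has probability at most $2\pr[\Po(k/2)<6]\le\eul^{-k/4}$. As $\binom nu\eul^{-ku/4}\le(\eul k^2\eul^{-k/4})^u=o(1)$, the bound on $|K|$ follows.

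The event $\{K=K_0\}$ is the intersection of two events:
\begin{enumerate}[(a)]
\item every literal over $K_0$ heads at least $3q$ clauses of $\Pi_0$ inside $K_0$;
\item there is no non-empty $U\subset V\setminus K_0$ such that every literal over $U$ heads at least $3q$ clauses of $\Pi_0$ inside $K_0\cup U$.
\end{enumerate}
Event (a) depends only on clauses inside $K_0$. Event (b) depends only on the other clauses and is decreasing. Thus, given $K$, the literals over $K$ head independent numbers of clauses inside $K$, each Poisson conditioned to be at least $3q$, and the tails are uniform. For each literal, pick $3q$ of these clauses at random for the reserves.

The number left over is stochastically dominated by the unconditioned Poisson variable, as one sees by stopping a Poisson process at its $3q$-th point. By Harris' inequality, the clauses not inside $K$ are also dominated by their unconditioned law. Hence all non-reserve clauses of $\Pi_0$ can be embedded in a formula $\Pi_0'$ that, given $K$, is distributed as $\Pi(V,2kn)$ and is independent of the reserves.

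The clauses of $\Pi_1$ inside $K$ form a Poisson formula of mean size $(r-2k-1)n(N/n)^k$. If $N\ge(1-k^{-2})n$, this is at least $qr_1N$ by \eqref{eqParam}, and we split off the $q$ bulks by thinning. The mantle consists of the rest of $\Pi_1$, fresh independent copies of the bulks, $\Pi_0'$ and $\Pi_2$. If $N<(1-k^{-2})n$, we run {\tt Forge}$(K)$ independently.
\end{proof}

\section{Proof strategy}\label{Sec_strategy}

In Section~\ref{Sec_second} we show that the set $K$ handed to {\tt Forge} does become part of a core.

\begin{proposition}\label{Prop_second}
Uniformly for all $K$ of size at least $(1-k^{-2})n$, the output of {\tt Forge}$(K)$ has the following property \whp\ There are at least $\exp(\beta n/4)$ solutions of $\hat\Phi_+$, with distinct restrictions to $K$, under which $K$ is $q$-locked in $\hat\Phi_-$.
\end{proposition}

Below the threshold we bring any two clusters together in three stages. Let
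\[
\delta=k^{-0.3},\qquad\eta=k^{-1.1},
\]
and write $\one$ for the all-true assignment. The next proposition is proved in Section~\ref{Sec_conn}.

\begin{proposition}\label{Prop_conn}
If $0<r\le(1-\eps)2^k\ln2/k$, then \whp\ $\Phi$ has the following properties.
\begin{enumerate}[(i)]
\item Every cluster contains a solution within distance $\delta n$ of $\one$.
\item Any two clusters contain solutions within distance $\eta n$ of each other.
\item Any two solutions within distance $\eta n$ belong to the same cluster, and no cluster has a frozen variable.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{Thm_main} and~\ref{Thm_core}]
If $\hat\Phi_-\subset\Phi^*\subset\hat\Phi_+$, then the assignments from Proposition~\ref{Prop_second} satisfy $\Phi^*$, and under each of them $K$ is $q$-locked in $\Phi^*$. So Theorem~\ref{Thm_core} follows from Proposition~\ref{Prop_sandwich}. Its case $q=1$ and Fact~\ref{Fact_locked} give Theorem~\ref{Thm_main}(ii). In particular, by monotonicity $\Phi$ is satisfiable \whp\ at all smaller densities. Theorem~\ref{Thm_main}(i) now follows from Proposition~\ref{Prop_conn}.
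\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_long}]
We may assume $\eps\le0.01$ and apply Theorem~\ref{Thm_core} with $q=2$. Suppose that $K$ is $2$-locked under $\sigma$, and that a solution $\tau$ differs from $\sigma$ within $K$ on a set $U$ of size $1\le u\le5^{-k}n$. Every clause inside $K$ supported by a variable of $U$ under $\sigma$ must contain a second variable of $U$. There are at least $2u$ such clauses. The probability that $\Phi^*$ contains such a configuration is at most
\[
\sum_{1\le u\le5^{-k}n}\binom nu\binom m{2u}\Big(\frac{ku}n\Big)^{4u}\le\sum_{1\le u\le5^{-k}n}\Big(\frac{\eul^34^kk^4u}n\Big)^u=o(1).
\]
So \whp\ a step of length at most $5^{-k}n$ cannot change the values on $K$. After such a step $K$ is still $2$-locked, and the assertion follows by induction.
\end{proof}

\section{Proof of Proposition~\ref{Prop_second}}\label{Sec_second}

\noindent\emph{We retain the notation of Section~\ref{Sec_forge} and fix $K$ with $N=|K|\ge(1-k^{-2})n$.}

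\subsection{Overview}
We construct real weights $g(\sigma)$ that vanish unless $\sigma$ is an assignment of the desired kind, and show that their average has mean $1$ and variance $o(1)$. The patterns that matter are those with at most one true entry. Their indicators can be imitated, up to Fourier level four, by very small functions that live on the remaining patterns.

\begin{lemma}\label{Lemma_imitate}
Let $h\in\{k-1,k\}$, let $\mathcal R\subset\{\pm1\}^h$ be the set of vectors with at most one entry $+1$, and let $a$ be the indicator of a point of $\mathcal R$. There is a function $b$ that vanishes on $\mathcal R$ such that $\|b\|_\infty\le2k^42^{-h}$ and $\hat b(A)=\hat a(A)$ for all $A$ with $0\le|A|\le4$.
\end{lemma}

\begin{proof}
There are at most $k^4$ such sets $A$. The matrix $(\Erw[\one\{x\notin\mathcal R\}x_Ax_B])_{|A|,|B|\le4}$ differs from the identity by at most $(h+1)2^{-h}$ in each entry. So it has an inverse of $\ell^\infty$-operator norm at most $2$. Let $(y_B)$ be the image of $(\hat a(A))$ under this inverse. Since $|\hat a(A)|=2^{-h}$, the function $b(x)=\one\{x\notin\mathcal R\}\sum_By_Bx_B$ has the required properties.
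\end{proof}

On $\{\pm1\}^k$ let $a_0$ be the indicator of the all-false pattern, and for $j\in[k]$ let $a_j$ be the indicator of the pattern that is true at $j$ only. Let $b_j$ be the function that Lemma~\ref{Lemma_imitate} provides for $a_j$, and put $d_j=a_j-b_j$. Then
\begin{equation}\label{eqd}
\hat d_j(A)=0\quad(|A|\le4),\qquad\|a_j\|_1,\ \|b_j\|_\infty,\ \|d_j\|_1\le3k^42^{-k}.
\end{equation}
On $\{\pm1\}^{k-1}$ let $a$ be the indicator of the all-false pattern and $b$ the corresponding function. Put
\[
\psi=1-a+b,\qquad\zeta=1-2^{k-1}a.
\]
The function $\psi$ vanishes at the all-false pattern, has mean $1$ and has no Fourier mass on levels $1,\dots,4$. Also $\|\psi-1\|_2^2\le2^{2-k}$. The function $\zeta$ has mean $0$ and $\|\zeta\|_2^2\le2^{k-1}$.

\subsection{The weights}
Let $M=k^2$. A \emph{state} is a triple $(\alpha,t,\iota)$ from
\[
\Sigma=\{(0,t,0):0\le t\le M\}\cup\{(1,t,0):1\le t\le M\}\cup\{(0,M,1)\}.
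\]
Given $\vs=(\alpha_v,t_v,\iota_v)_{v\in K}\in\Sigma^K$ and a clause $C$ with variables $v_1,\dots,v_k\in K$, let $f_0=d_0$ and, for $j\in[k]$,
\begin{equation}\label{eqf}
f_j=\alpha_{v_j}d_j+t_{v_j}b_j=\alpha_{v_j}a_j+(t_{v_j}-\alpha_{v_j})b_j.
\end{equation}
Set $\phi_{\vs,\sigma}(C)=\sum_{j=0}^kf_j(x(C,\sigma))$. The two expressions in \eqref{eqf} lead to two cancellations. On low Fourier levels the state $(1,t,0)$ looks like $(0,t,0)$. At a variable that supports no clause it looks like $(0,t-1,0)$.

Consider one layer and $v\in K$. Let $u_v(\sigma)$ be the product of $\psi$ over the tail patterns of the three reserve clauses headed by the literal of $v$ that is false under $\sigma$. Let $\chi_v(\sigma)$ be the product of $\zeta$ over the tail patterns of the three reserve clauses headed by the true literal. The weight of the layer is
\[
W(\sigma)=\sum_{\vs\in\Sigma^K}\ \prod_{v\in K}(-1)^{\alpha_v+\iota_v}u_v(\sigma)\chi_v(\sigma)^{\iota_v}\prod_{C\in\text{bulk}}(1-\phi_{\vs,\sigma}(C)).
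\]
With $W_1,\dots,W_q$ the weights of the layers, define
\[
g(\sigma)=\prod_{i=1}^qW_i(\sigma)\prod_{C\in\text{mantle}}\big(1-d_0(x(C,\sigma))\big),\qquad Y=2^{-n}\sum_\sigma g(\sigma).
\]

\begin{lemma}\label{Lemma_first}
If $g(\sigma)\ne0$, then $\sigma$ satisfies $\hat\Phi_+$ and $K$ is $q$-locked in $\hat\Phi_-$ under $\sigma$. Moreover, $\Erw g(\sigma)=1$.
\end{lemma}

\begin{proof}
At the all-false pattern we have $d_0=1$ and $f_j=0$ for $j\ge1$. So a violated bulk or mantle clause contributes a factor $0$. A violated reserve clause makes some $u_v$ vanish.

Suppose that $v\in K$ supports no clause of some layer, and fix the states of all other variables. In the bulk, $a_j(x(C,\sigma))=0$ whenever $v_j=v$. By \eqref{eqf}, the terms in which $v$ has state $(1,t,0)$ and $(0,t-1,0)$ cancel for $1\le t\le M$. In the reserve we have $\chi_v(\sigma)=1$, so the states $(0,M,0)$ and $(0,M,1)$ cancel too. Hence the layer has weight $0$. This proves the first assertion.

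By \eqref{eqPoisson} and \eqref{eqd}, the mantle factor has mean $1$. As $b_j$ has mean $2^{-k}$, the product over the bulk has mean $\exp(-\lambda\sum_vt_v)$. Further, $\Erw u_v=1$ and $\Erw[u_v\chi_v]=0$. Therefore
\[
\Erw W(\sigma)=\Big(\sum_{t=0}^M\eul^{-\lambda t}-\sum_{t=1}^M\eul^{-\lambda t}\Big)^N=1.\qedhere
\]
\end{proof}

\subsection{Pairs of assignments}
Fix $\sigma,\tau$ and let $\rho_v=\sigma_v\tau_v$. Let $\theta$ be the average of $\rho$ over $K$ and $\bar\theta$ its average over $V$, so that $|\theta-\bar\theta|\le2k^{-2}$. By independence, \eqref{eqPoisson} and \eqref{eqNoise},
\begin{equation}\label{eqPair}
\Erw[g(\sigma)g(\tau)]=G^q\exp\big((r+1)n\scal{d_0}{d_0}_{\bar\theta}\big),\qquad
G=\sum_{\vs,\vs'}\eul^{Q(\vs,\vs')}\prod_{v\in K}\omega_v(s_v,s'_v).
\end{equation}
Here $Q=r_1N\,\Erw[\phi_{\vs,\sigma}(C)\phi_{\vs',\tau}(C)]$ for a uniform clause $C$ over $K$, and
\begin{align*}
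\omega_v(s,s')&=(-1)^{\alpha+\alpha'+\iota+\iota'}\eul^{-\lambda(t+t')}\kappa_v(\iota,\iota'),&
\kappa_v(\iota,\iota')&=\begin{cases}
\scal\psi\psi_\theta^3\,\scal{\zeta^\iota}{\zeta^{\iota'}}_\theta^3&\text{if }\rho_v=1,\\
\scal\psi{\zeta^{\iota'}}_\theta^3\,\scal{\zeta^\iota}\psi_\theta^3&\text{if }\rho_v=-1.
\end{cases}
\end{align*}
The properties of $\psi$ give $|\kappa_v(0,0)-1|\le2^{4-k}|\theta|^3$. Since $\zeta$ has mean zero, $|\scal f\zeta_\theta|\le|\theta|\|f\|_2\|\zeta\|_2$ for every $f$. Thus $|\kappa_v(\iota,\iota')|\le8^k|\theta|^3$ if $(\iota,\iota')\ne(0,0)$.

Let $\omega^0$ be obtained from $\omega_v$ by replacing $\kappa_v$ with $\one\{\iota=\iota'=0\}$, and let $\omega^1_v=\omega_v-\omega^0$. Write $\|\cdot\|$ for the sum of absolute values over $\Sigma^2$. As $\lambda\ge\ln2$, and as $\iota=1$ forces $t=M$, we have
\begin{equation}\label{eqOmega}
\|\omega^0\|\le9,\qquad\|\omega_v^1\|\le(9\cdot2^{4-k}+7\cdot2^{-M}8^k)|\theta|^3\le0.8^k|\theta|^3.
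\end{equation}

Say that a function of $(\vs,\vs')$ has \emph{mass} at most $w$ if it is a sum of terms, each depending on the states of at most two variables, whose sup norms add up to at most $w$. Its $j$-th power is then a sum of terms, each depending on at most $2j$ variables, whose sup norms add up to at most $w^j$.

\begin{lemma}\label{Lemma_small}
If $|\theta|\le1/2$, then $|G|\le\exp(0.9^kN|\theta|^3)$.
\end{lemma}

\begin{proof}
Let $f'_j$ be defined by \eqref{eqf} from $\vs'$. Averaging over the signs of $C$ gives
\begin{equation}\label{eqQ}
Q=r_1N\sum_{i,j=0}^k\sum_{A\subset[k]}\Erw_{v_1,\dots,v_k}\Big[\hat f_i(A)\hat f'_j(A)\prod_{h\in A}\rho_{v_h}\Big].
\end{equation}
Split $Q=Q_{\rm lo}+Q_{\rm hi}$ according to whether $|A|\le4$ or $|A|\ge5$. For $|A|\le4$ we have $\hat f_0(A)=0$ and $\hat f_i(A)=t_{v_i}\hat a_i(A)$ for $i\ge1$. So $Q_{\rm lo}$ depends only on the numbers $t_v,t'_v$, and
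\begin{equation}\label{eqLo}
|Q_{\rm lo}|\le r_1k^6M^24^{-k}\,|\{v:t_v\ne0\}|\le|\{v:t_v\ne0\}|.
\end{equation}
For all $A$ we have $|\hat f_i(A)|\le k^72^{-k}$ by \eqref{eqd}. Averaging \eqref{eqQ} over the $v_h$ with $h\notin\{i,j\}$ produces a factor $\theta^{|A\setminus\{i,j\}|}$. Hence $Q_{\rm hi}$ has mass at most
\[
r_1N(k+1)^2k^{14}4^{-k}\sum_{h\ge5}\binom kh|\theta|^{h-2}\le64\lambda k^{15}(3/4)^kN|\theta|^3\le yN,\qquad\text{where }y=0.8^k|\theta|^3.
\]

Now expand $\eul^{Q_{\rm hi}}$ in \eqref{eqPair} as a power series, and multiply out $\prod_v(\omega^0+\omega^1_v)$. Consider a term in which $\omega^1_v$ is chosen on a set $U$ and the factor from $Q_{\rm hi}^j$ depends on a set $T$ of at most $2j$ variables. If $v\notin U\cup T$, then $\alpha_v,\alpha'_v$ enter only through the sign of $\omega^0$. Summing over them cancels all states of $v$ except the one with $t_v=t'_v=0$, which has weight $1$. After this summation \eqref{eqLo} gives $\eul^{Q_{\rm lo}}\le\eul^{|U|+2j}$. We bound the sums over the states in $U\cup T$ by \eqref{eqOmega} and obtain
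\[
|G|\le\sum_{U\subset K}(\eul y)^{|U|}\sum_{j\ge0}\frac{(81\eul^2yN)^j}{j!}\le\exp\big((\eul+81\eul^2)yN\big)\le\exp(0.9^kN|\theta|^3).\qedhere
\]
\end{proof}

\begin{lemma}\label{Lemma_large}
Let $z=((1+\theta)/2)^{k-1}$. For all $\theta$ we have $|G|\le\big(1+z/(\eul^\lambda-1)\big)^N\exp(o_k(1)N)$.
\end{lemma}

\begin{proof}
Expand $Q$ using $f_0=a_0-b_0$ and the second expression in \eqref{eqf}. By \eqref{eqd}, the products that involve some $b_j$ have total mass at most $k^{O(1)}2^{-k}N$.

Given $v_1,\dots,v_k$, the mean of $a_i(x(C,\sigma))a_j(x(C,\tau))$ is $2^{-k}$ for one particular value of $(\rho_{v_1},\dots,\rho_{v_k})$ and is $0$ for all others. Leaving aside the pairs with $i=j\ge1$, each value arises from at most two pairs $(i,j)$. These products therefore have total mass at most $2r_12^{-k}N=2\lambda N/k$. The pairs $i=j\ge1$ can be evaluated exactly, and we find
\[
Q=\lambda z\sum_{v\in K:\,\rho_v=1}\alpha_v\alpha'_v+Q',\qquad\text{where $Q'$ has mass at most $3\lambda N/k$.}
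\]
Absorb the first sum into the local weights by setting $\tilde\omega_v=\omega_v\exp(\lambda z\alpha\alpha'\one\{\rho_v=1\})$. Then $\|\tilde\omega_v\|\le10\eul^\lambda$. By \eqref{eqOmega} and the inequality $\eul^{\lambda z}-1\le z(\eul^\lambda-1)$,
\[
\Big|\sum_{s,s'}\tilde\omega_v(s,s')\Big|\le1+\Big(\sum_{t=1}^M\eul^{-\lambda t}\Big)^2(\eul^{\lambda z}-1)+\eul^\lambda0.8^k\le\Lambda:=1+\frac z{\eul^\lambda-1}+\eul^\lambda0.8^k.
\]
Expand $\eul^{Q'}$ as a power series. In a term from $(Q')^j$, each of the at most $2j$ variables involved contributes at most $10\eul^\lambda$, and every other variable contributes at most $\Lambda$. As $\Lambda\ge1$, we get $|G|\le\Lambda^N\exp(300\lambda\eul^{2\lambda}N/k)$. The lemma follows because $\lambda$ is bounded in terms of $\eps$.
\end{proof}

\subsection{Summing over the overlap}
We bound the mantle factor in \eqref{eqPair} in the same two ways. By \eqref{eqd},
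\begin{align}
(r+1)\scal{d_0}{d_0}_{\bar\theta}&\le9k^82^{-k}\sum_{h\ge5}\binom kh|\bar\theta|^h\le0.9^k|\bar\theta|^3&&\text{if }|\bar\theta|\le0.6,\label{eqM1}\\
(r+1)\scal{d_0}{d_0}_{\bar\theta}&\le(r+1)\scal{a_0}{a_0}_{\bar\theta}+o_k(1)\le\gamma\Big(\frac{1+\bar\theta}2\Big)^k+o_k(1)&&\text{for all }\bar\theta.\label{eqM2}
\end{align}
The second moment $\Erw Y^2$ is the average of \eqref{eqPair} over a uniform $\rho\in\{\pm1\}^V$. We distinguish three ranges.

\emph{Case 1: $|\theta|\le1/2$.} By Lemma~\ref{Lemma_small}, \eqref{eqM1} and Cauchy--Schwarz, the contribution is at most
\[
\big(\Erw\exp(N|\theta|^3/8)\cdot\Erw\exp(n|\bar\theta|^3/8)\big)^{1/2}.
\]
The variable $\exp(N|\theta|^3/8)$ tends to $1$ in probability. Its second moment is at most $\Erw\exp(N\theta^2/4)\le\sqrt2$, so its mean tends to $1$. The same applies to $\bar\theta$. Thus the contribution is at most $1+o(1)$.

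\emph{Case 2: $|\theta|>1/2$ and $\theta\le1-k^{-1/2}$.} This range has probability at most $2\exp(-N/8)$. By Lemma~\ref{Lemma_large} and \eqref{eqM2}, the absolute value of \eqref{eqPair} is at most $\exp(o_k(1)n)$. The contribution is $o(1)$.

\emph{Case 3: $\theta>1-k^{-1/2}$.} This range has probability at most $2^{-n}\exp(o_k(1)n)$. By Lemma~\ref{Lemma_large}, \eqref{eqM2} and \eqref{eqParam}, its contribution, even with absolute values, is at most
\begin{equation}\label{eqDiag}
\exp\Big(n\big(-\ln2+\gamma-q\ln(1-\eul^{-\lambda})+o_k(1)\big)\Big)\le\exp(-\beta n/2).
\end{equation}

So $\Erw Y^2\le1+o(1)$. Since $\Erw Y=1$, Chebyshev's inequality gives $Y\ge1/2$ \whp\ For $\pi\in\{\pm1\}^K$ let $Y_\pi$ be the part of the sum $Y$ that comes from assignments extending $\pi$. Then $\Erw\sum_\pi Y_\pi^2$ is the contribution of $\theta=1$. By \eqref{eqDiag} and Markov's inequality, $\sum_\pi Y_\pi^2\le\exp(-\beta n/3)$ \whp\ By Cauchy--Schwarz, \whp
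\[
|\{\pi:Y_\pi\ne0\}|\ge Y^2\Big/\sum_\pi Y_\pi^2\ge\exp(\beta n/4).
\]
Together with Lemma~\ref{Lemma_first} this proves Proposition~\ref{Prop_second}.\qed

\section{Proof of Proposition~\ref{Prop_conn}}\label{Sec_conn}

\noindent\emph{In this section $\lambda=kr/2^k\le(1-\eps)\ln2$. Recall that $\delta=k^{-0.3}$ and $\eta=k^{-1.1}$.}

\subsection{Free variables}
Let $\sigma$ be an assignment and $S\subset V$. We write $\cB(\sigma,S)$ for the collection of clauses that have no true literal outside $S$. A clause \emph{$S$-blocks} $w\notin S$ if it has exactly one true literal outside $S$ and this literal belongs to $w$. A variable $w\notin S$ is \emph{$S$-free} if no clause $S$-blocks it. These notions depend only on the values of $\sigma$ outside $S$. Note that $\cB(\sigma,\emptyset)$ consists of the violated clauses, and that a variable is $\emptyset$-free if and only if it supports no clause. For $\Phi$, the definitions give the following.

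\begin{fact}\label{Fact_flip}
Suppose that $w$ is $S$-free under $\sigma$ and $S'\subset S$. Then $w$ is $S'$-free, and $\cB(\sigma^w,S')$ consists of the clauses of $\cB(\sigma,S')$ that do not contain $w$. In particular, if $\sigma$ is a solution, then so is $\sigma^w$.
\end{fact}

All the probabilistic input is collected in one lemma. The precise constant $\ln2$ is needed only for (P1).

\begin{lemma}\label{Lemma_typical}
There is $\xi=\xi(\eps)>0$ such that \whp\ $\Phi$ has the following properties.
\begin{enumerate}
\item[(P1)] For all $\sigma$ and all $|S|\le2\eta n$, at least $\xi n$ variables are $S$-free.
\item[(P2)] For all $\sigma$, all $|S|\le2\eta n$ and all $R\subset V\setminus S$ with $|R|\ge\delta n/10$, all but at most $\delta^2n$ of the clauses that $S$-block some variable have at least $0.95k|R|/n$ false literals over $R$.
\item[(P3)] For all $\sigma$ and all sets $R,\Delta$ of size at least $\delta n/10$, there are at most $0.75k|R||\Delta|/n$ triples $(C,w,v)$ such that $w\in R$, $v\in\Delta$ and the clause $C$ has exactly two true literals, which belong to $w$ and $v$.
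\item[(P4)] Let $\sigma,\tau$ be within distance $k^{-0.19}n$ of $\one$ and let $|S|\le\eta n$. Let $R$ be the set of all $w\notin S$ with $\sigma_w=\tau_w$ that are $S$-free under $\sigma$ and $\emptyset$-free under $\tau$. Then $|\cB(\sigma,S)|\le n$, and all but at most $\eta n/4$ clauses of $\cB(\sigma,S)$ have at least $k/20$ literals over $R$.
\item[(P5)] Any $j\le n/(100k)$ clauses contain at least $kj/2$ variables. At most $\sqrt n$ variables lie on a cycle of the variable--clause incidence graph that passes through at most three clauses.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that (P1)--(P4) fail with exponentially small probability in $\Pi(V,rn)$. Below, $c$ stands for small absolute positive constants. Given $\sigma,S$, there are $n+|S|$ literals that are false or belong to $S$; call them \emph{passive}. The numbers of clauses that $S$-block the variables outside $S$ are independent Poisson variables with mean $\lambda(1+|S|/n)^{k-1}$. This mean is $\lambda+o_k(1)$ if $|S|\le2\eta n$.

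(P1) Each variable outside $S$ is $S$-blocked with probability at most $p=1-2^{-1+\eps/2}<1/2$. Choose $0<\xi<1/2$ so small that $\ln2+2H(\xi)+(1-2\xi)\ln p<0$. As $2\eta\le\xi$, a union bound over $\sigma$, $S$ and the set of free variables bounds the failure probability by $2^n\exp(2H(\xi)n)p^{(1-2\xi)n}$.

(P2) The expected number of blocking clauses is at most $n$. In such a clause the $k-1$ other literals are independent uniform passive literals. By the Chernoff bound, the number of exceptional clauses is Poisson with mean at most $n\exp(-ck\delta)$. It exceeds $\delta^2n$ with probability at most $\exp(-ck\delta^3n/2)$. Since $k\delta^3=k^{0.1}$, this outweighs the at most $8^n$ choices of $\sigma,S,R$.

(P3) Put $y=k|R||\Delta|/n\ge k^{0.4}n/100$. The count is a sum of independent Poisson variables with coefficients $1$ and $2$, and its mean is at most $\lambda y\le0.7y$. It exceeds $0.75y$ with probability at most $\exp(-cy)$, which again outweighs $8^n$ choices.

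(P4) There are at most $\exp(k^{-0.18}n)$ choices of $\sigma,\tau,S$. Fix one, and let $Z=\{w\notin S:\sigma_w=\tau_w\}$, so that $|Z|=(1-o_k(1))n$. A clause that keeps $w\in Z$ out of $R$ has exactly one true literal over $Z$, namely that of $w$. A clause of $\cB(\sigma,S)$ has none. Hence the events $\{w\in R\}$, $w\in Z$, are independent of each other and of $\cB(\sigma,S)$. Each has probability at least $\eul^{-1.4}>0.24$. So $|R|\ge n/5$ except with probability $\exp(-cn)$.

Condition on such an $R$. The size of $\cB(\sigma,S)$ is Poisson with mean at most $n/k$, and exceeds $n$ with probability at most $(\eul/k)^n$. Its clauses consist of independent uniform passive literals. The number of them with fewer than $k/20$ literals over $R$ is thus Poisson with mean at most $n\exp(-ck)$. It exceeds $\eta n/4$ with probability at most $\exp(-ck\eta n/8)$. Since $k\eta=k^{-0.1}$, the union bound applies.

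(P5) We work in $\Phi^*$. If $j$ clauses contain fewer than $kj/2$ variables, then at least $kj/2$ of their positions repeat an earlier variable. The probability that this occurs for some $j$ clauses is at most
\[
\binom mj2^{kj}\Big(\frac{kj}n\Big)^{kj/2}\le\Big(\eul k4^k\Big(\frac{kj}n\Big)^{k/2-1}\Big)^j.
\]
The sum over $1\le j\le n/(100k)$ is $o(1)$. Finally, the expected number of cycles through at most three clauses is bounded as $n\to\infty$.
\end{proof}

From now on we assume (P1)--(P5), and the argument is deterministic. Note that $\xi\ge\delta/10$ and $2\eta\le1/(100k)$.

\subsection{Approaching the all-true assignment}
For a solution $\sigma$ let $\Delta(\sigma)$ be the set of false variables. Let $L(\sigma)$ be the number of clauses supported by a variable of $\Delta(\sigma)$. We aim to shrink $\Delta$ while keeping $L$ below $0.9|\Delta|$, so that $\Delta$ never runs out of free variables.

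\begin{lemma}\label{Lemma_drift}
Let $\sigma$ be a solution with $|\Delta(\sigma)|\ge\delta n$, and let $R$ be a set of at least $\delta n/10$ variables that are $\emptyset$-free. Then some $w\in R$ satisfies $L(\sigma^w)\le L(\sigma)+k$. If $L(\sigma)\ge0.85|\Delta(\sigma)|$, then some $w\in R$ satisfies $L(\sigma^w)\le L(\sigma)-1$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(\sigma)$. A variable $w\in R$ supports no clause under $\sigma$. It supports none under $\sigma^w$ either, because $\sigma$ is a solution. So a clause counted by $L(\sigma^w)$ but not by $L(\sigma)$ has exactly two true literals under $\sigma$, one of $w$ and one of a variable in $\Delta$. Conversely, a clause counted by $L(\sigma)$ that contains a false literal of $w$ is not counted by $L(\sigma^w)$. By (P3) and (P2),
\[
\frac1{|R|}\sum_{w\in R}\big(L(\sigma^w)-L(\sigma)\big)\le\frac kn\Big(0.75|\Delta|-0.95\big(L(\sigma)-\delta^2n\big)\Big)\le\frac kn\big(0.76|\Delta|-0.95L(\sigma)\big).
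\]
The right hand side is at most $k$. If $L(\sigma)\ge0.85|\Delta|$, it is at most $-0.04k\delta\le-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_conn}(i)]
Suppose that $|\Delta|>\delta n$ throughout some cluster. A solution that minimises $L-0.9|\Delta|$ over the cluster has $L<0.85|\Delta|$, for otherwise (P1) and Lemma~\ref{Lemma_drift} would give a better neighbour.

We can therefore choose $\sigma$ in the cluster to minimise $|\Delta|$ subject to $L\le0.9|\Delta|$. At least $0.1|\Delta(\sigma)|\ge\delta n/10$ variables of $\Delta(\sigma)$ are $\emptyset$-free. Apply Lemma~\ref{Lemma_drift} to this set. We obtain a free $w\in\Delta(\sigma)$ with $L(\sigma^w)\le L(\sigma)-1$ or $L(\sigma^w)\le0.85|\Delta(\sigma)|+k$. Either way $L(\sigma^w)\le0.9(|\Delta(\sigma)|-1)=0.9|\Delta(\sigma^w)|$, contrary to the choice of $\sigma$.
\end{proof}

\subsection{Closing the gap}

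\begin{proof}[Proof of Proposition~\ref{Prop_conn}(ii)]
Take solutions $\sigma,\tau$ from the two clusters within distance $\delta n$ of $\one$. Let $D$ be the set on which they differ. As long as $|D|>\eta n$, we choose $S\subset D$ of size $\lfloor\eta n\rfloor$ and carry out the following round. Assume for the moment that $\sigma,\tau$ stay close enough to $\one$ for (P4) to apply.

While $|\cB(\sigma,S)|>\eta n/2$, at least half of the clauses of $\cB(\sigma,S)$ have at least $k/20$ variables in the set $R$ from (P4). So some $w\in R$ occurs in at least a $k/(40n)$ fraction of the clauses of $\cB(\sigma,S)$. We flip $w$ in both $\sigma$ and $\tau$. By Fact~\ref{Fact_flip} both remain solutions, and $\cB(\sigma,S)$ loses the clauses containing $w$. The set $D$ does not change. Since initially $|\cB(\sigma,S)|\le n$, this stops after at most
\[
1+\frac{40n}k\ln\frac2\eta\le\frac{50n\ln k}k
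\]
flips. Now select one true literal in each of the at most $\eta n/2$ clauses left in $\cB(\sigma,S)$. In $\sigma$, flip the unselected variables of $S$ one at a time. No clause becomes violated, and $|D|$ drops by at least $\eta n/3$. This ends the round.

There are at most $6\delta/\eta=6k^{0.8}$ rounds. Hence, by induction on the number of flips, the distances of $\sigma$ and $\tau$ from $\one$ never exceed
\[
3\delta n+300k^{-0.2}n\ln k\le k^{-0.19}n.
\]
So (P4) does apply throughout, and we finish with $|D|\le\eta n$.
\end{proof}

\subsection{The last variables}
It remains to handle sets of disagreements that may be as small as a single variable. A \emph{sequence of $S$-free flips} is one in which each variable is $S$-free at the moment it is flipped. By Fact~\ref{Fact_flip}, such a sequence adds no clause to $\cB(\,\cdot\,,S')$ for any $S'\subset S$. We first show that progress can be made when $\cB(\sigma,S)$ is large.

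\begin{lemma}\label{Lemma_step}
If $|S|\le2\eta n$ and $|\cB(\sigma,S)|\ge\eta n/2$, then some sequence of $S$-free flips removes a clause from $\cB(\sigma,S)$.
\end{lemma}

\begin{proof}
By (P5) the clauses of $\cB(\sigma,S)$ contain at least $k^{-0.1}n/4$ variables, which is more than $2\eta n+\delta^2n+\sqrt n$. By (P1), we may apply (P2) with $R$ the set of $S$-free variables. Thus one of the variables of these clauses, say $y$, has three properties: it is not in $S$, it lies on no cycle through at most three clauses, and every clause $C$ that $S$-blocks it contains a false literal of an $S$-free variable $w_C$.

The absence of short cycles through $y$ implies that the $w_C$ are distinct, that no clause contains two of them, and that $C$ is the only clause containing both $y$ and $w_C$. So we can flip the $w_C$ in turn, each being still $S$-free. Afterwards every former blocker of $y$ has a second true literal outside $S$, and the other clauses containing $y$ are unaffected. Hence $y$ is $S$-free, and we flip it as well. Now no clause containing $y$ is left in $\cB(\,\cdot\,,S)$.
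\end{proof}

The next lemma reduces the general case to this one by growing $S$, in the manner of~\cite{Haxell}.

\begin{lemma}\label{Lemma_tree}
For every $\sigma$ and every set $D$ with $1\le|D|\le\eta n$, some sequence of $D$-free flips leads to an assignment $\sigma'$ with $|\cB(\sigma',D)|<|D|$.
\end{lemma}

\begin{proof}
Suppose not, and let $J=\lceil\eta n/2\rceil$. For variables $w_1,\dots,w_j$ with $0\le j\le J$, write $S_i=D\cup\{w_1,\dots,w_i\}$. Call $(\sigma';w_1,\dots,w_j)$ \emph{admissible} if $\sigma'$ can be reached from $\sigma$ by $D$-free flips, and each $w_i$ is a variable outside $S_{i-1}$ that occurs in a clause of $\cB(\sigma',S_{i-1})$. Choose an admissible tuple whose \emph{signature}
\[
\big(|\cB(\sigma',S_0)|,\dots,|\cB(\sigma',S_j)|,\infty,\dots,\infty\big),
\]
padded to length $J+1$, is lexicographically least. We claim that
\begin{equation}\label{eqStuck}
\text{for $0\le i\le j$, no sequence of $S_i$-free flips removes a clause from }\cB(\sigma',S_i).
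\end{equation}
Indeed, suppose that such a sequence leads to $\sigma''$. Its flips are $D$-free, and $\cB(\sigma'',S_h)\subset\cB(\sigma',S_h)$ for all $h\le i$. Let $h$ be the first index for which the inclusion is strict. Then $(\sigma'';w_1,\dots,w_h)$ is admissible and has a smaller signature, a contradiction.

By \eqref{eqStuck} and Fact~\ref{Fact_flip}, $w_i$ is not $S_{i-1}$-free. A clause that $S_{i-1}$-blocks it belongs to $\cB(\sigma',S_i)\setminus\cB(\sigma',S_{i-1})$. Since $|\cB(\sigma',D)|\ge|D|$ by assumption, we conclude that
\[
|\cB(\sigma',S_j)|\ge|D|+j=|S_j|.
\]
As $|S_j|\le2\eta n$, (P5) shows that these clauses contain a variable outside $S_j$. If $j<J$, appending that variable gives a smaller signature. If $j=J$, then Lemma~\ref{Lemma_step} contradicts \eqref{eqStuck}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_conn}(iii)]
Let $\sigma,\tau$ be solutions that differ on a set $D$ with $1\le|D|\le\eta n$. They agree outside $D$, so the flips from Lemma~\ref{Lemma_tree} are $D$-free for both. They lead, within the respective clusters, to solutions $\sigma',\tau'$ that still differ exactly on $D$.

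Every clause supported under $\sigma'$ by a variable of $D$ lies in $\cB(\sigma',D)$, which has fewer than $|D|$ members. So some $v\in D$ supports no clause. Flipping $v$ in $\sigma'$ gives a solution closer to $\tau'$, and induction on $|D|$ shows that $\sigma$ and $\tau$ lie in the same cluster.

Finally, Lemma~\ref{Lemma_tree} with $D=\{v\}$ shows that every cluster contains a solution under which a given variable $v$ supports no clause. Hence $v$ is not frozen.
\end{proof}

\end{document}
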